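\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\pb}{\overline\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\langle}
\newcommand{\Ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[$H^2$ corona problem on symmetric domains]
{The $H^2$ corona problem with two generators: all bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $H^2$ corona problem asks whether bounded holomorphic functions with
$\sum|f_j|^2\ge\delta^2>0$ satisfy $f_1H^2+\dots+f_mH^2=H^2$. The answer is
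known to be positive for the ball and the polydisc. We solve the problem with
two generators for the Hardy space on the Shilov boundary of an arbitrary
bounded symmetric domain in $\C^n$, with the bound $C(n)\delta^{-2n-2}$ for the
solution. On the same domains we prove a Wolff type theorem on ideals, a version
for $k\times(k+1)$ matrices, and the corona theorem with any finite number of
generators when $\sum|f_j|^2$ is close enough to a constant. The proof rests on
a Green formula of higher order, which is built from the determinant of the
associated cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notation}

\begin{list}{}{\setlength{\labelwidth}{55pt}\setlength{\leftmargin}{62pt}%
\setlength{\itemsep}{.3pc}}
\item[$D$] a bounded symmetric domain in $\C^n$, not necessarily irreducible, in
its standard realization as a convex circled domain;
\item[$S$, $\sigma$] the Shilov boundary of $D$, and the probability measure on
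$S$ invariant under the linear automorphisms of $D$;
\item[$H^\infty$] the algebra of bounded holomorphic functions in $D$;
\item[$H^2$] the space of holomorphic functions in $D$ with
\[
\|h\|_2^2:=\sup_{0<r<1}\int_S|h(r\zeta)|^2d\sigma(\zeta)<\infty ;
\]
its $\C^k$-valued version is denoted by $H^2(\C^k)$;
\item[$|\cdot|$] the Euclidean norm of a vector, or the operator norm of a matrix;
\item[$\p^\alpha$, $\pb^\beta$] holomorphic and antiholomorphic partial
derivatives, in multi-index notation;
\item[$dV$] Lebesgue measure in $\C^n$.
\end{list}

\medskip
The letter $C$ stands for constants which depend only on $n$ and on the integers
$k$, $s$, $l$ of the statement being proved.

\setcounter{section}{-1}
\section{Introduction and main results}

Let $f_1,\dots,f_m\in H^\infty$ satisfy
\begin{equation}\label{corona}
0<\delta^2\le\sum_{j=1}^m|f_j(z)|^2\le1\qquad\forall z\in D.
\end{equation}
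The $H^2$ corona problem asks whether the equation
\begin{equation}\label{bezout}
f_1g_1+\dots+f_mg_m=h
\end{equation}
has a solution $g\in H^2(\C^m)$ for every $h\in H^2$. Testing on reproducing
kernels shows that a lower bound as in \eqref{corona} is necessary.

In the unit disc, the positive answer is equivalent to Carleson's corona theorem
\cite{Car}. In several variables one cannot expect bounded solutions. A recent
preprint of Pan, Wang and Yu \cite{PWY} gives counterexamples to the $H^\infty$
corona theorem, with two generators, in the ball and in the polydisc.%
\footnote{The positive claims made in \cite{Pat} are incompatible with these
examples. Our proofs use neither paper.}
These examples lift to every bounded symmetric domain of dimension at least two,
since such a domain retracts holomorphically onto the bidisc or onto the ball
of $\C^2$.

For solutions in Hardy spaces there is a long line of positive results. It
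begins with the work of Varopoulos \cite{Var} on two generators and $h=1$. Amar
\cite{Amar} solved \eqref{bezout} with two generators in the ball. Andersson
\cite{And} treated smooth domains with a plurisubharmonic defining function, and
Andersson and Carlsson \cite{AC} obtained $H^p$ estimates in strictly
pseudoconvex domains; see \cite{Xing} for recent work on pseudoconvex domains
with $C^2$ boundary. For the polydisc the problem was solved by Lin \cite{Lin};
see also Treil and Wick \cite{TW}.

Thus the answer is known for the ball and the polydisc. We are not aware of any
solution for an irreducible symmetric domain of rank at least two, even for
$m=2$ and $h=1$. A typical example is the domain of strictly contractive
$2\times2$ matrices, for which $S$ is the unitary group $U(2)$. The earlier
methods use either a hypersurface boundary or a product structure, and here
there is neither. The usual singular integral estimates are also missing: in the
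Lie ball, for instance, $H^p$ is not complemented in $L^p(\sigma)$ when $p\ne2$
\cite{Bek}.

Our main result settles the problem with two generators in all ranks.

\begin{thm}\label{t-corona}
Let $D\subset\C^n$ be a bounded symmetric domain, and let $f_1,f_2\in H^\infty$
satisfy \eqref{corona}. Then for every $h\in H^2$ there is
$g=(g_1,g_2)\in H^2(\C^2)$ such that
\[
f_1g_1+f_2g_2=h,\qquad \|g\|_2\le C(n)\,\delta^{-2n-2}\|h\|_2 .
\]
\end{thm}

We prove it in a form which allows matrices and common zeroes.

\begin{thm}\label{t-ideal}
Let $F$ be a $k\times(k+1)$ matrix with entries in $H^\infty$, let
$\tau\in H^\infty$, and suppose that
\begin{equation}\label{size}
|F(z)|\le1,\qquad |\tau(z)|^2\le\det\bigl(F(z)F(z)^*\bigr)\qquad\forall z\in D.
\end{equation}
Put $M=2n+2$ if $\tau$ is constant, and $M=2n+k+4$ otherwise. Then for every
$h\in H^2(\C^k)$ there is $g\in H^2(\C^{k+1})$ such that
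\[
Fg=\tau^Mh,\qquad\|g\|_2\le C(n,k)\|h\|_2 .
\]
\end{thm}

Theorem \ref{t-corona} is the case $k=1$, $\tau=\delta$.

\begin{rem}
For $k=1$ and general $\tau$ we get
\[
|\tau|^2\le|f_1|^2+|f_2|^2\quad\Longrightarrow\quad
\tau^{2n+5}H^2\subset f_1H^2+f_2H^2 .
\]
This is an analogue of Wolff's theorem on ideals. In the disc Wolff's exponent is
$3$, see \cite{Gar}, and much finer size conditions are known \cite{Tr}. We have
not tried to optimize the exponents.
\end{rem}

\begin{cor}\label{c-taylor}
For any $f=(f_1,f_2)$ with entries in $H^\infty$, the Taylor spectrum of the pair
of multiplications by $f_1,f_2$ on $H^2$ is the closure of $f(D)$.
\end{cor}

For three or more generators we do not solve the problem in full. We obtain the
following partial result.

\begin{thm}\label{t-many}
There is $c=c(n)>0$ such that, if $f_1,\dots,f_m\in H^\infty$ satisfy
\eqref{corona} with $\delta^2\ge1-c/m$, then for every $h\in H^2$ equation
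\eqref{bezout} has a solution with $\|g\|_2\le4\|h\|_2$.
\end{thm}

\section{Reduction to a distance estimate}

We state here an estimate for the distance to $H^2$ and deduce Theorem
\ref{t-ideal} from it. The estimate itself is proved in Sections \ref{s-green}
and \ref{s-main}.

\subsection{Smooth functions of bounded holomorphic functions}\label{s-class}
If $h\in H^2$, then the functions $h(r\,\cdot)$ converge in $L^2(\sigma)$ as
$r\to1$, and the limit has norm $\|h\|_2$. Point evaluations in $D$ are
continuous on $H^2$. For these standard facts see \cite{HM,Kor}.

Denote by $\cN$ the set of all finite sums
\begin{equation}\label{class}
u=\sum_i\psi_i(B)\,p_i ,
\end{equation}
where $B=(B_1,\dots,B_s)$ is any finite tuple of functions in $H^\infty$,
$\psi_i\in C^{2n}(\C^s)$ and $p_i\in H^2$. This is a vector space. It contains
$H^2$ and is invariant under multiplication by $H^\infty$.

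The functions $B(r\,\cdot)$ converge on $S$ boundedly and in measure. So for
$u\in\cN$ the functions $u(r\,\cdot)$ converge in $L^2(\sigma)$, and the limit is
given by \eqref{class} with the boundary values of $B$ and $p_i$. We denote the
norm of this limit by $\|u\|_2$.

\begin{thm}\label{t-main}
Let $B=(B_1,\dots,B_s)$, where $B_j\in H^\infty$ and $\|B_j\|_\infty\le1$. Let
$h=(h_1,\dots,h_l)\in H^2(\C^l)$ and $u\in\cN$. Suppose that almost every
$z\in D$ has a neighborhood in which
\begin{equation}\label{local}
u=a+\sum_{i=1}^l\phi_i(B)\,h_i ,
\end{equation}
where $a$ is holomorphic, the $\phi_i$ are $C^\infty$ near $B(z)$, and
\begin{equation}\label{derivs}
\bigl|\p^\alpha\pb^\beta\phi_i(B(z))\bigr|\le1\qquad
\text{for }|\alpha|,|\beta|\le n .
\end{equation}
Then there is $b\in H^2$ such that $\|u-b\|_2\le C(n,s,l)\|h\|_2$.
\end{thm}

The functions $a$ and $\phi_i$ may depend on $z$, and no bound on $a$ is assumed.
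The assumption $u\in\cN$ is only qualitative. The representation \eqref{class} of
$u$ may involve a different tuple, and it does not affect the constant.

\subsection{The kernel bundle}\label{s-kernel}
Let $F$ be as in Theorem \ref{t-ideal}, and let $F^{(j)}$ be $F$ with its $j$th
column deleted. Define the column $\omega=(\omega_1,\dots,\omega_{k+1})^T$ by
$\omega_j=(-1)^j\det F^{(j)}$. Let $A_j$ be the $(k+1)\times k$ matrix obtained
from $(-1)^j\operatorname{adj}F^{(j)}$ by inserting a zero row in the $j$th place.
Cramer's rule and the Cauchy--Binet formula give
\[
F\omega=0,\qquad FA_j=\omega_jI,\qquad|\omega|^2=\det(FF^*)\le1 .
\]
Also $|A_j|\le1$, since the adjugate of a contraction is a contraction. If $k=1$,
then $\omega=(-f_2,f_1)^T$.

Where $\omega\ne0$, the kernel of $F$ is the line spanned by $\omega$. Let $\Pi$
be the orthogonal projection onto this line. If $Fg=\tau^Mh$, then $(I-\Pi)g$ is
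determined by $h$, and the whole problem is to control the non-holomorphic
section $\Pi g$. Splitting by such a projection, and applying Green's formula to
the resulting sections, is the technique used in the disc by Treil
\cite[Sections 1, 2]{Tr} and by Treil and Wick \cite{TW}.

\subsection{Deduction of Theorem \ref{t-ideal}}
We may assume that $\tau\not\equiv0$, so that $\omega\ne0$ almost everywhere.

We may also assume that $F$ and $\tau$ are holomorphic and satisfy \eqref{size} in
$D'=r^{-1}D\supset\overline D$ for some $r<1$. Indeed, in general we solve the
problem for $F(r\,\cdot)$ and $\tau(r\,\cdot)$, with the same $h$. The solutions
are bounded in $H^2(\C^{k+1})$ uniformly in $r$, and any weak limit point as
$r\to1$ solves the original problem.

\smallskip\noindent\emph{A solution without estimates.}
Skoda's theorem \cite{Sko} says that a holomorphic function $\theta$ on a
pseudoconvex domain in $\C^n$ is a combination of
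$\omega_1,\dots,\omega_{k+1}$ with holomorphic coefficients, provided that
\[
\int|\theta|^2|\omega|^{-2\kappa-2}dV<\infty\qquad
\text{for some }\kappa>\min(n,k).
\]
Apply it in $D'$ with $\theta=\tau^{k+2}$ and $\kappa=k+1$. We get
$\tau^{k+2}=\sum_j\gamma_j\omega_j$, where the $\gamma_j$ are holomorphic in $D'$
and hence bounded in $D$. Put
\[
p=\sum_j\gamma_jA_jh,\qquad g^0=\tau^{M-k-2}p .
\]
Then $p,g^0\in H^2(\C^{k+1})$ and $Fg^0=\tau^Mh$. Define
\[
u=\frac{\La g^0,\omega\Ra}{|\omega|^2},\qquad\text{so that}\quad\Pi g^0=u\,\omega,
\]
and put $u=0$ where $\omega=0$.

\smallskip\noindent\emph{The function $u$ belongs to $\cN$.}
If $\tau$ is constant, then $|\omega|\ge|\tau|>0$. In this case
$u=\sum_i\psi_i(\omega)g^0_i$, where $\psi_i$ is any smooth function equal to
$\overline w_i/|w|^2$ for $|w|\ge|\tau|$.

Otherwise, take a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on
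$[2,\infty)$. For $(w,t)\in\C^{k+1}\times\C$ put
\[
\psi_i(w,t)=t^{M-k-2}\,\frac{\overline w_i}{|w|^2}\,
\chi\Bigl(\frac{|t|^2}{|w|^2}\Bigr),\qquad\psi_i(0,t)=0 .
\]
This function is smooth outside the origin and positively homogeneous of degree
$M-k-3=2n+1$. Therefore it belongs to $C^{2n}(\C^{k+2})$. Since
$|\tau|\le|\omega|$, we have $u=\sum_i\psi_i(\omega,\tau)p_i\in\cN$.

\smallskip\noindent\emph{The local form of $u$.}
Let $\omega(z)\ne0$, and choose $j$ for which $|\omega_j(z)|$ is maximal. Near $z$
the holomorphic vector $g^0-\tau^MA_jh/\omega_j$ lies in the kernel of $F$. Hence
\begin{equation}\label{g0}
g^0=a\,\omega+\frac{\tau^M}{\omega_j}A_jh
\end{equation}
with the holomorphic function $a=g^0_j/\omega_j$. It follows that
\[
u=a+\sum_i\phi_{ij}(\omega,\tau)\,(A_jh)_i,\qquad
\phi_{ij}(w,t)=\frac{t^M\,\overline w_i}{w_j|w|^2}.
\]
The function $\phi_{ij}$ is smooth where $w_j\neq0$, and it is positively
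homogeneous of degree $M-2\ge2n$. So its derivatives of order at most $2n$ are
bounded by a constant $C_0=C_0(n,k)$ on the set
\[
\bigl\{(w,t):\ |t|\le|w|\le\sqrt{k+1}\,|w_j|,\quad 0<|w|\le1\bigr\},
\]
which contains $(\omega(z),\tau(z))$.

\smallskip\noindent\emph{Correction of the solution.}
Apply Theorem \ref{t-main} with $B=(\omega,\tau)$, and with the $(k+1)^2$
functions $C_0(A_jh)_i$ in place of $h_1,\dots,h_l$. It gives $b\in H^2$ with
$\|u-b\|_2\le C\|h\|_2$. Put $g=g^0-b\,\omega$. Then $Fg=\tau^Mh$, and by
\eqref{g0}
\[
g=(u-b)\,\omega+\frac{\tau^M}{\omega_j}(I-\Pi)A_jh .
\]
Thus $|g|\le|u-b|+\sqrt{k+1}\,|h|$ wherever $\omega\ne0$, and by continuity
everywhere in $D$. This gives $\|g\|_2\le C\|h\|_2$. \hfill\qed

\begin{proof}[Proof of Corollary \ref{c-taylor}]
After subtracting constants, it is enough to decide when the Koszul complex
\[
0\longrightarrow H^2\xrightarrow{\ (-f_2,f_1)^T\ }H^2(\C^2)
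\xrightarrow{\ (f_1,f_2)\ }H^2\longrightarrow0
\]
is exact. Suppose that $|f|\ge\delta>0$. The first map is injective, and the
second is onto by Theorem \ref{t-corona}, applied to a multiple of $f$. If
$f_1g_1+f_2g_2=0$, then $g=a\,(-f_2,f_1)^T$ with $a$ holomorphic and
$|a|\le|g|/\delta$, so $a\in H^2$. Thus the complex is exact.

If $f$ vanishes at a point of $D$, the second map is not onto. So the Taylor
spectrum contains $f(D)$, and it remains to recall that the spectrum is closed.
\end{proof}

\section{A Green type formula and embedding lemmas}\label{s-green}

\subsection{The box operator}
The next lemma contains all that we need from the theory of symmetric domains.
It restates a known property of the box, or generalized wave, operator; for the
use of this operator in Bergman spaces see \cite{BBGRS,CP}.

\begin{lm}\label{l-box}
There exist a differential operator $L=\sum_{|\alpha|\le n}c_\alpha\p^\alpha$ with
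holomorphic coefficients in $D$, and a smooth plurisubharmonic function $\varphi$
in $D$, with the following property. If $d\mu=e^{-\varphi}dV$, and $A^2$ is the
space of holomorphic functions in $L^2(\mu)$, then $L$ is a unitary operator from
$H^2$ onto $A^2$.
\end{lm}

\begin{proof}
We use three classical facts.

(a) The Cayley transform $\mathbf c$ maps $D$ biholomorphically onto a Siegel
domain
\[
\cD=\{(z,\zeta)\in\C^N\times\C^{n-N}:\ \im z-\Phi(\zeta,\zeta)\in\Omega\}.
\]
Here $\Omega\subset\R^N$ is a symmetric cone, and $\Phi$ is a Hermitian map with
$\Phi(\zeta,\zeta)\in\overline\Omega\setminus\{0\}$ for $\zeta\ne0$. Let
$H^2(\cD)$ be the space of holomorphic functions with finite squared norm
\[
\sup_{y\in\Omega}\int|G(x+iy+i\Phi(\zeta,\zeta),\zeta)|^2\,dx\,dV(\zeta).
\]
There is a holomorphic function $\jmath$ without zeroes such that
$h\mapsto\jmath\cdot(h\circ\mathbf c^{-1})$ is unitary from $H^2$ onto $H^2(\cD)$;
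see \cite{Kor}.

(b) If $\Omega$ is irreducible of rank $r$, and $\Delta$ is its determinant, a
polynomial of degree $r$ positive on $\Omega$, then
\begin{equation}\label{gamma}
\int_\Omega e^{-\La\xi,y\Ra}\Delta(y)^{t-N/r}dy=\Gamma_\Omega(t)\Delta(\xi)^{-t},
\qquad\xi\in\Omega,\quad t>N/r-1,
\end{equation}
with $0<\Gamma_\Omega(t)<\infty$; see \cite[Chapter VII]{FK}.

(c) The Paley--Wiener theorem; see \cite{KS} and \cite[Chapter 1]{CP}. The space
$H^2(\cD)$ consists exactly of the functions
\[
G(z,\zeta)=\int_\Omega e^{i\La\xi,z\Ra}\widehat G(\xi,\zeta)\,d\xi ,
\]
with $\widehat G$ measurable and entire in $\zeta$, for which
\begin{equation}\label{PW}
(2\pi)^N\int_\Omega\int|\widehat G(\xi,\zeta)|^2
e^{-2\La\xi,\Phi(\zeta,\zeta)\Ra}dV(\zeta)\,d\xi<\infty ,
\end{equation}
and \eqref{PW} is the squared norm of $G$. Let $\rho$ be a positive multiple of a
product of nonnegative powers of the determinants of the irreducible factors of
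$\Omega$. The Bergman space on $\cD$ with the weight
$\rho(\im z-\Phi(\zeta,\zeta))$ has the same description, with the factor
$\widetilde\rho(\xi)=\int_\Omega e^{-2\La\xi,y\Ra}\rho(y)\,dy$ inserted in
\eqref{PW}.

\smallskip
Suppose first that $\Omega$ is irreducible, and let $q=\lceil N/(2r)\rceil$.
Since $N\ge r$, we have $qr\le N$. Put
\[
Q=\Delta^q,\qquad\rho=\mathrm{const}\cdot\Delta^{2q-N/r}.
\]
By \eqref{gamma} the constant can be chosen so that $\widetilde\rho=Q^{-2}$. For a
reducible cone let $Q$ and $\rho$ be the products of these functions over the
irreducible factors. In all cases $\deg Q\le N\le n$ and $\widetilde\rho=Q^{-2}$.
The operator $Q(-i\p_z)$ multiplies $\widehat G$ by $Q(\xi)$. So by (c) it maps
$H^2(\cD)$ unitarily onto the Bergman space with the weight $\rho$.

Next, for $\xi\in\Omega$ the function $-\La\xi,\im z-\Phi(\zeta,\zeta)\Ra$ is
convex in $(z,\zeta)$. Apply \eqref{gamma} with $t=N/r$ to an irreducible factor,
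exchanging $\xi$ and $y$. H\"older's inequality then shows that
$-\log\Delta(\im z-\Phi(\zeta,\zeta))$ is convex. The exponents in $\rho$ are
nonnegative, so $-\log\rho(\im z-\Phi(\zeta,\zeta))$ is convex, and in particular
plurisubharmonic.

It remains to transfer the operator and the weight to $D$ by means of (a). The
change of variables adds the pluriharmonic function $-\log|\det\mathbf c'|^2$ to
$\varphi$.
\end{proof}

We fix $L$ and $\mu$ from now on, and write $\|\cdot\|_\mu$ for the norm in
$L^2(\mu)$. Define $\overline L$ by $\overline Lv=\overline{L\overline v}$. The
operator $L$ commutes with every $\p/\p\overline z_j$ and with multiplication by
antiholomorphic functions. Hence it commutes with $\overline L$, and
\begin{equation}\label{split}
L\overline L(a\overline b)=La\,\overline{Lb}\qquad
\text{for holomorphic }a,b .
\end{equation}

\subsection{The chain rule and an embedding}
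Let $B=(B_1,\dots,B_s)$, where $B_j\in H^\infty$ and $\|B_j\|_\infty\le1$. For a
function $v$ of class $C^n$ near a point $z\in D$, put
\[
L_\alpha v(z)=\frac1{\alpha!}L\bigl((B-B(z))^\alpha v\bigr)(z),\qquad
[v](z)=\Bigl(\sum_{|\gamma|\le n}|L(B^\gamma v)(z)|^2\Bigr)^{1/2}.
\]
Here $\alpha$ and $\gamma$ are multi-indices with $s$ entries. For fixed $z$ the
quantity $[v](z)$ is a seminorm in $v$. We have $L_\alpha=0$ if $|\alpha|>n$, and
the binomial formula gives
\begin{equation}\label{La}
|L_\alpha v|\le C[v] .
\end{equation}
Since $L$ is an isometry on $H^2$, we get the embedding
\begin{equation}\label{embed}
\int_D[h]^2d\mu=\sum_{|\gamma|\le n}\|B^\gamma h\|_2^2\le C\|h\|_2^2
\qquad\forall h\in H^2 .
\end{equation}
It takes the place of the Carleson measure estimates used in the disc.

\begin{lm}\label{l-chain}
Let $\phi$ be of class $C^{2n}$ near $B(z)$. If $v$ is of class $C^n$ near $z$,
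and $a,b$ are holomorphic near $z$, then at the point $z$
\begin{align}
L\bigl(\phi(B)v\bigr)&=\sum_{|\alpha|\le n}\p^\alpha\phi(B)\,L_\alpha v,
\label{chain1}\\
L\overline L\bigl(\phi(B)\,a\overline b\bigr)&=\sum_{|\alpha|,|\beta|\le n}
\p^\alpha\pb^\beta\phi(B)\,L_\alpha a\,\overline{L_\beta b}.\label{chain2}
\end{align}
In particular, if $|\p^\alpha\pb^\beta\phi(B(z))|\le K$ for
$|\alpha|,|\beta|\le n$, then at $z$
\begin{equation}\label{chain3}
[\phi(B)v]\le CK[v],\qquad
\bigl|L\overline L\bigl(\phi(B)\,a\overline b\bigr)\bigr|\le CK[a][b].
\end{equation}
\end{lm}

\begin{proof}
Both sides of \eqref{chain1} and \eqref{chain2} depend only on the Taylor
polynomial of $\phi$ of degree $2n$ at $B(z)$. So we may take
\[
\phi(w)=(w-B(z))^\alpha\,\overline{(w-B(z))^\beta}.
\]
In \eqref{chain1} the antiholomorphic factor commutes with $L$. Both sides
therefore vanish if $\beta\ne0$, and both equal $\alpha!\,L_\alpha v(z)$ if
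$\beta=0$. By \eqref{split}, both sides of \eqref{chain2} equal
$\alpha!\beta!\,L_\alpha a(z)\overline{L_\beta b(z)}$.

The first bound in \eqref{chain3} follows from \eqref{La} and \eqref{chain1},
applied to the functions $w^\gamma\phi(w)$. The second follows from \eqref{La}
and \eqref{chain2}.
\end{proof}

\subsection{Green's formula}
The isometry of Lemma \ref{l-box} extends to an identity for functions which are
not holomorphic.

\begin{lm}\label{l-green}
If $u\in\cN$, then $Lu\in L^2(\mu)$, $L\overline L|u|^2\in L^1(\mu)$, and
\begin{equation}\label{green}
\|u\|_2^2=\int_DL\overline L|u|^2\,d\mu .
\end{equation}
\end{lm}

\begin{proof}
Write $u$ in the form \eqref{class}, scaled so that $\|B_j\|_\infty\le1$. Then
$Lu\in L^2(\mu)$ by \eqref{chain3} and \eqref{embed}. The function $|u|^2$ is a
finite sum of terms $\phi(B)a\overline b$ with $\phi\in C^{2n}(\C^s)$ and
$a,b\in H^2$. So it suffices to prove that
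\begin{equation}\label{green2}
\int_S\phi(B)\,a\overline b\,d\sigma
=\int_DL\overline L\bigl(\phi(B)\,a\overline b\bigr)\,d\mu .
\end{equation}
By \eqref{chain3} and \eqref{embed} the integral on the right converges
absolutely. Moreover, both sides are continuous in $\phi$ for the $C^{2n}$ norm
on the closed unit polydisc of $\C^s$. In this norm $\phi$ is a limit of
polynomials in $w$ and $\overline w$. Finally, for
$\phi(w)=w^\alpha\overline w^\beta$, formula \eqref{split} turns \eqref{green2}
into
\[
\La B^\alpha a,B^\beta b\Ra_{H^2}=\La L(B^\alpha a),L(B^\beta b)\Ra_{A^2},
\]
which holds because $L$ is unitary.
\end{proof}

\subsection{Distance to the Bergman space}
Let $P$ be the orthogonal projection of $L^2(\mu)$ onto $A^2$. We use
H\"ormander's theorem in the following form.

\begin{lm}\label{l-horm}
Let $B=(B_1,\dots,B_s)$ be bounded and holomorphic in $D$, with
$\sup|B|^2-\inf|B|^2\le\Lambda$. Let $v\in C^1(D)\cap L^2(\mu)$, and let
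$W\in L^1(\mu)$. Suppose that at almost every point
\[
\pb v=\sum_j\lambda_j\,\overline{dB_j}\qquad\text{for some numbers $\lambda_j$
with}\quad\sum_j|\lambda_j|^2\le W .
\]
Then $\|v-Pv\|_\mu^2\le e^\Lambda\int_DW\,d\mu$.
\end{lm}

\begin{proof}
Let $\Psi$ be smooth and strictly plurisubharmonic in $D$. H\"ormander's theorem
\cite{Hor,Dem} gives a solution of $\pb v_0=\pb v$ such that
\[
\int_D|v_0|^2e^{-\Psi}dV\le\int_D|\pb v|_\Psi^2\,e^{-\Psi}dV ,
\]
provided that the right side is finite. Here $|\cdot|_\Psi$ is the norm dual to
the complex Hessian of $\Psi$.

Take $\Psi=\varphi+|B|^2+\eta|z|^2$ with $\eta>0$. Its Hessian on a vector $X$ is
at least $\sum_j|dB_j(X)|^2$. So $|\pb v|^2_\Psi\le W$ by the Cauchy--Schwarz
inequality, and
\[
\|v_0\|_\mu^2\le\exp\bigl(\Lambda+\eta\sup_D|z|^2\bigr)\int_DW\,d\mu .
\]
Since $v-v_0\in A^2$, we have $\|v-Pv\|_\mu\le\|v_0\|_\mu$. Now let $\eta\to0$.
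\end{proof}

\section{Main estimates}\label{s-main}

\subsection{Proof of Theorem \ref{t-main}}
All brackets $[\,\cdot\,]$ below refer to the tuple $B$ in the statement of the
theorem. Put $[h]^2=\sum_i[h_i]^2$ and $H=\|h\|_2$. By \eqref{embed},
\begin{equation}\label{hH}
\int_D[h]^2d\mu\le CH^2 .
\end{equation}

\smallskip\noindent\emph{Step 1: the choice of $b$.}
We have $Lu\in C^1(D)$, and $Lu\in L^2(\mu)$ by Lemma \ref{l-green}. Consider a
point where \eqref{local} and \eqref{derivs} hold. Since $L$ commutes with $\pb$
and with antiholomorphic factors, at this point
\[
\pb(Lu)=\sum_j\lambda_j\,\overline{dB_j},\qquad
\lambda_j=\sum_iL\Bigl(\frac{\p\phi_i}{\p\overline w_j}(B)\,h_i\Bigr).
\]
By \eqref{chain1}, \eqref{La} and \eqref{derivs} we have $|\lambda_j|\le C[h]$.
So Lemma \ref{l-horm}, with $\Lambda=s$, gives $\|Lu-PLu\|_\mu\le CH$.

The operator $L$ maps $H^2$ \emph{onto} $A^2$, so $PLu=Lb$ for some $b\in H^2$.
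Replace $u$ by $u-b$. This preserves the hypotheses of the theorem, and now
\begin{equation}\label{Lu}
\|Lu\|_\mu\le CH .
\end{equation}
We have to show that $\|u\|_2\le CH$.

\smallskip\noindent\emph{Step 2: a pointwise estimate.}
Let $|\gamma|\le n$ and $v=B^\gamma u$. We claim that almost everywhere
\begin{equation}\label{pointwise}
\bigl|\,L\overline L|v|^2-|Lv|^2\,\bigr|\le C\,[h]\,\bigl([u]+[h]\bigr).
\end{equation}
Fix a point where \eqref{local} and \eqref{derivs} hold. Near it $v=v_0+v_1$,
where
\[
v_0=B^\gamma a,\qquad v_1=\sum_iB^\gamma\phi_i(B)\,h_i .
\]
The function $v_0$ is holomorphic, so $L\overline L|v_0|^2=|Lv_0|^2$ by
\eqref{split}. Thus the terms quadratic in $v_0$ cancel, and
\[
L\overline L|v|^2-|Lv|^2
=2\re\Bigl(L\overline L(v_1\overline v_0)-Lv_1\,\overline{Lv_0}\Bigr)
+L\overline L|v_1|^2-|Lv_1|^2 .
\]
The bounds \eqref{derivs} persist, with $C$ in place of $1$, for the functions
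$w^\gamma\phi_i$ and $w^\gamma\phi_i\,\overline{w^\gamma\phi_j}$. Hence by
\eqref{chain3}, at our point,
\[
|Lv_1|\le[v_1]\le C[h],\qquad
|L\overline L(v_1\overline v_0)|\le C[h][v_0],\qquad
\bigl|L\overline L|v_1|^2\bigr|\le C[h]^2 .
\]
Again by \eqref{chain3},
\[
|Lv_0|\le[v_0]\le[v]+[v_1]\le C\bigl([u]+[h]\bigr).
\]
These inequalities prove \eqref{pointwise}.

\smallskip\noindent\emph{Step 3: closing the estimate.}
Define $J\ge0$ by
\[
J^2=\int_D[u]^2d\mu=\sum_{|\gamma|\le n}\|L(B^\gamma u)\|_\mu^2 .
\]
Each $B^\gamma u$ belongs to $\cN$, so $J<\infty$ by Lemma \ref{l-green}.
Integrate \eqref{pointwise}, using \eqref{green}, \eqref{hH} and the
Cauchy--Schwarz inequality. We get
\begin{equation}\label{twosided}
\Bigl|\,\|B^\gamma u\|_2^2-\|L(B^\gamma u)\|_\mu^2\,\Bigr|\le CH(J+H),
\qquad|\gamma|\le n .
\end{equation}
We use this inequality in both directions. For $\gamma=0$, together with
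\eqref{Lu}, it gives
\begin{equation}\label{uS}
\|u\|_2^2\le CH(J+H).
\end{equation}
For general $\gamma$, since $|B^\gamma|\le1$, it gives
\[
\|L(B^\gamma u)\|_\mu^2\le\|u\|_2^2+CH(J+H)\le CH(J+H).
\]
Summing over $\gamma$ we find $J^2\le CH(J+H)$. As $J$ is finite, this implies
$J\le CH$. Now \eqref{uS} gives $\|u\|_2\le CH$. \hfill\qed

\medskip
This completes the proofs of Theorems \ref{t-corona} and \ref{t-ideal}.

\subsection{Many generators}
If $|f|$ is almost constant, then $L$ almost commutes with $f$.

\begin{lm}\label{l-comm}
Let $f:D\to\C^m$ be holomorphic and $1-\e\le|f|^2\le1$, where $0<\e\le1/2$. Then
\[
\|L(fh)-fLh\|_\mu\le C(n)\sqrt\e\,\|h\|_2\qquad\forall h\in H^2 .
\]
\end{lm}

\begin{proof}
For a positive integer $t$ put $G_t=L(f^{\otimes t}h)$. This function takes values
in $(\C^m)^{\otimes t}$, and $\|G_t\|_\mu=\|f^{\otimes t}h\|_2\le\|h\|_2$.

Fix $z\in D$. Let $\lambda=|f(z)|$ and $x=f(z)/\lambda$. Near $z$ we can write
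\[
f=\lambda e^{\ell}x+y,
\]
where $\ell$ and $y$ are holomorphic, $y\perp x$, $\ell(z)=0$ and $y(z)=0$. Since
$\ell(z)=0$, the functions
\[
X(t)=L(e^{t\ell}h)(z),\qquad Y(t)=L(e^{t\ell}yh)(z)
\]
are polynomials in $t$ of degree at most $n$. In these terms
\begin{equation}\label{comm}
L(fh)(z)-f(z)Lh(z)=\lambda\bigl(X(1)-X(0)\bigr)x+Y(0).
\end{equation}

The component of $G_t(z)$ along $x^{\otimes t}$ is $\lambda^tX(t)$. Next, the
$t+1$ subspaces $x^{\otimes i}\otimes x^\perp\otimes x^{\otimes(t-i)}$,
$0\le i\le t$, are mutually orthogonal. The component of $G_{t+1}(z)$ in each of
them has norm $\lambda^t|Y(t)|$.

Let $\nu=\lfloor1/\e\rfloor$ and $T=\{\nu,2\nu,\dots,(n+1)\nu\}$. For $t\in T$ we
have $\lambda^{2t}\ge(1-\e)^{(n+1)/\e}\ge4^{-n-1}$, and therefore
\[
|X(t)|\le C|G_t(z)|,\qquad|Y(t)|\le C\nu^{-1/2}|G_{t+1}(z)| .
\]
Lagrange interpolation in the variable $t/\nu$ gives
\[
|X(1)-X(0)|\le\frac C\nu\max_{t\in T}|X(t)|,\qquad
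|Y(0)|\le C\max_{t\in T}|Y(t)| .
\]
So by \eqref{comm}
\[
|L(fh)-fLh|\le C\nu^{-1/2}\sum_{t\in T}\bigl(|G_t|+|G_{t+1}|\bigr)
\]
at every point of $D$. It remains to take norms in $L^2(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-many}]
Put $\e=c/m$, where $c\le1/5$ will be chosen below. Define the operator
$R:(A^2)^m\to A^2$ by $R(a_1,\dots,a_m)=\sum f_ja_j$.

For $a\in A^2$ apply Lemma \ref{l-horm} with $v=\overline f_ja$,
$B=f/\sqrt\e$, $\Lambda=1$ and $W=\e|a|^2$. It gives
$\|(I-P)(\overline f_ja)\|_\mu^2\le e\,\e\|a\|_\mu^2$. Hence
\[
\|R^*a\|^2=\sum_j\|P(\overline f_ja)\|_\mu^2
\ge(1-\e-em\e)\|a\|_\mu^2\ge\tfrac14\|a\|_\mu^2 .
\]

The unitary operator $L$ transforms the map $g\mapsto\sum f_jg_j$ from
$H^2(\C^m)$ to $H^2$ into $R+E$, where $E$ is the row with the entries
$(Lf_j-f_jL)L^{-1}$. By Lemma \ref{l-comm},
\[
\|E\|\le C(n)\sqrt{m\e}=C(n)\sqrt c .
\]
Choose $c$ so that this is at most $1/4$. Then
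$\|(R+E)^*a\|\ge\|a\|_\mu/4$ for all $a\in A^2$. So $R+E$ has a right inverse of
norm at most $4$.
\end{proof}

\section{Concluding remarks}

Two features of the argument make it independent of the rank. First, we never
estimate individual derivatives of the data. They enter only through the
combinations $L_\alpha h$, which are iterated commutators of $L$ with
multiplication operators. The embedding \eqref{embed} for these combinations is
automatic.

Second, $L$ is an isometry, and not merely an isomorphism. This is why the terms
quadratic in the unknown function cancel in \eqref{twosided}. The error that
remains is linear in $J$, and so it can be absorbed.

\subsection{An open problem}
The shape $k\times(k+1)$ was used in Section \ref{s-kernel}, where it supplied a
bounded holomorphic section $\omega$ spanning the kernel of $F$. This allowed us
to apply $L$ to the scalar coefficient of $\Pi g^0$. For a row of three or more
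functions the minors no longer give a frame of the kernel. The Koszul complex
then leads to $\pb$-equations for forms of higher degree, and for these we have
no analogue of Theorem \ref{t-main}.

\begin{prob}
Let $D$ be an irreducible bounded symmetric domain of rank at least two, and let
$m\ge3$. Does \eqref{corona}, with an arbitrary $\delta>0$, imply that
$f_1H^2+\dots+f_mH^2=H^2$?
\end{prob}

\end{document}
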